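# Holomorphic structures on principal bundles and Brauer groups of 2-complete manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Grauert, every topological principal bundle with complex Lie structure group over a Stein manifold admits a holomorphic structure. We prove the same over every 2-complete manifold, and in particular over every non-compact connected complex surface. The statement is false for 3-complete manifolds.

We deduce a positive answer to Grothendieck's question on the Brauer group for all 2-complete manifolds. In dimension at most three, every torsion class is represented by a holomorphic Azumaya algebra whose degree is the order of the class.

## 1. Introduction

The problem of finding holomorphic structures on topological bundles goes back to Oka's work on the second Cousin problem. Grauert [Gra] solved it for principal bundles over Stein manifolds. For the theory that grew out of his work, we refer to Forstnerič [For].

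Andreotti and Grauert [AG] placed Stein manifolds at the bottom of a hierarchy. A smooth real function on an $n$-dimensional complex manifold is *$q$-convex* if its Levi form has at least $n-q+1$ positive eigenvalues at each point. The manifold is *$q$-complete* if it has a $q$-convex exhaustion function, and coherent cohomology then vanishes in degrees $\ge q$. The 1-complete manifolds are the Stein manifolds. By Greene–Wu [GW], every non-compact connected complex surface is 2-complete.

On a 2-complete manifold, the exponential sequence shows that each topological line bundle has a holomorphic structure. Our first result settles the corresponding non-abelian problem.

**Theorem A** (see Corollary 5.2). *Let $X$ be a 2-complete complex manifold and $G$ a complex Lie group. Then every topological principal $G$-bundle on $X$ admits a holomorphic structure.*

We know of no earlier proof of this statement, even for vector bundles of arbitrary rank. It is optimal in two respects: the holomorphic structure need not be unique, and 2-completeness cannot be weakened to 3-completeness (see Remark 5.3).

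We obtain Theorem A from the following approximation theorem. Here holomorphic structures are viewed as integrable partial connections (see Section 2).

**Theorem B** (see Theorem 5.1). *Let $\rho$ be a 2-convex exhaustion function on $X$, and let $P$ be a smooth principal $G$-bundle on $X$. Every holomorphic structure on $P$ over a sublevel set $\{\rho<c\}$ can be approximated, uniformly on compact sets, by holomorphic structures on $P$ over $X$.*

As in the proof of Grauert's theorem by Henkin–Leiterer [HL2], we enlarge the sublevel sets by small bumps. In the Stein case the bundle is trivial where the bump is attached, so it extends. In our case it need not extend, and it has to be deformed on the whole sublevel set. Runge approximation gives an almost integrable extension. However, this extension may be so large on the bump that an implicit function theorem cannot be applied to it. We therefore keep it in a normal form in which the integrability equation on the bump is linear. The remaining error is removed by a rapidly convergent iteration, a device used for integrability problems by Webster [Web].

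Grothendieck [Gro] asked when the Brauer group $\operatorname{Br}(X)$, defined by Azumaya algebras, equals the torsion subgroup $\operatorname{Br}'(X)$ of $H^2(X,\mathcal O_X^\times)$. Equality holds for finite-dimensional Stein spaces; see Benoist–Hotchkiss [BH]. Huybrechts–Schröer [HS] and Schröer [Sch] proved it for smooth compact surfaces, assuming in class VII the global spherical shell conjecture, a proof of which was recently announced in [OAI]. For general non-compact surfaces, the method of [Sch] requires hypotheses on $\pi_1$ and $\pi_2$. We remove these hypotheses.

**Theorem C** (see Theorem 5.4). *Let $X$ be a connected 2-complete complex manifold, for instance any non-compact connected complex surface. Then*
$$\operatorname{Br}(X)=\operatorname{Br}'(X)\cong H^3(X,\mathbb Z)_{\mathrm{tors}}.$$
*If $\dim X\le 3$, then every class of order $m$ is represented by a holomorphic Azumaya algebra of degree $m$.*

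The last assertion is a counterpart of de Jong's period–index theorem for algebraic surfaces [dJ].

### Outline

Section 2 collects basic facts on partial connections. In Section 3 we solve the $\bar\partial$-equation approximately for partial connections of small curvature. Section 4 treats a single bump and is the core of the paper. In Section 5 we deduce the three theorems.

### Notation and conventions

Manifolds are second countable and of pure dimension $n$. We assume $n\ge2$; on curves every partial connection is integrable and the results are immediate. Throughout, $G$ is a complex Lie group with Lie algebra $\mathfrak g$, and $P$ is a smooth principal $G$-bundle on $X$. We fix a Hermitian metric on $\operatorname{ad}P$. Pointwise norms are written $|\cdot|$ and supremum norms $\|\cdot\|_\infty$.

## 2. Partial connections

Our constructions converge only uniformly. In this section we show that this is sufficient.

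**Definition 2.1.** A *partial connection* $A$ on $P$ is given, in each smooth local trivialization, by a $\mathfrak g$-valued $(0,1)$-form. Under a change of trivialization $g$, this form becomes
$$A^g=\operatorname{Ad}(g^{-1})A+g^{-1}\bar\partial g.$$
Its *curvature* is $F_A=\bar\partial A+\frac12[A,A]$, and $A$ is *integrable* if $F_A=0$. Partial connections are smooth unless otherwise stated. For continuous $A$, integrability is meant in the sense of distributions.

By Koszul–Malgrange [KM], smooth integrable partial connections are the same as holomorphic structures on $P$. The operator $\bar\partial_A=\bar\partial+[A,\cdot\,]$ on forms with values in $\operatorname{ad}P$ satisfies
$$\bar\partial_A^2=[F_A,\cdot\,],\qquad \bar\partial_AF_A=0,\qquad F_{A+\alpha}=F_A+\bar\partial_A\alpha+\tfrac12[\alpha,\alpha].\tag{2.1}$$
If $A_k\to A$ and $F_{A_k}\to0$ locally uniformly, then $A$ is continuous and integrable.

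**Lemma 2.2.** *Every continuous integrable partial connection on a Hermitian manifold is a uniform limit of smooth integrable ones.*

*Proof.* Call a continuous map to a complex manifold *admissible* if its distributional $\bar\partial$, taken in holomorphic charts, is continuous. Mollification shows that admissible maps obey the chain rule for composition with holomorphic maps. It also shows that $A^g$ is integrable if $A$ is continuous and integrable and $g$ is admissible.

We first find local trivializations. After restricting to a small coordinate ball and rescaling, we may assume that $A$ is defined on the closed unit ball and that $\|A\|_\infty$ is small. On this ball, the $\bar\partial$-equation for continuous closed forms has continuous solutions with supremum estimates [HL1, Chapter 2]. Solve successively
$$\bar\partial e=\bar\partial A=-\tfrac12[A,A],\qquad \bar\partial u=A-e,$$
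with $\|e\|_\infty\le C\|A\|_\infty^2$ and $\|u\|_\infty\le C\|A\|_\infty$. For $g=\exp(-u)$ we get $\|A^g\|_\infty\le C\|A\|_\infty^2$.

On iterating, the products of these transformations converge uniformly, together with their $\bar\partial$-derivatives. Hence $A=h^{-1}\bar\partial h$ for an admissible map $h$ with values in a convex coordinate neighbourhood of $1\in G$. The map $h$ is smooth wherever $A$ is, since there it differs locally from a smooth solution by a holomorphic map.

Let $\chi$ be a cut-off function supported in the ball, and let $h_\delta$ be a mollification of $h$. In the chosen coordinates on $G$, put $h'=h+\chi(h_\delta-h)$. Then $h'^{-1}\bar\partial h'$ is integrable, equals $A$ off the support of $\chi$, and tends to $A$ uniformly as $\delta\to0$. It is smooth wherever $A$ was smooth, and in the interior of $\{\chi=1\}$.

The required size of the ball depends only on a local bound for $A$. We may therefore repeat this modification along a locally finite cover, with summable errors. ∎

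## 3. Estimates for the twisted $\bar\partial$-operator

We adapt the usual $L^2$ method to operators $\bar\partial_A$ whose square is small but need not vanish.

**Definition 3.1.** A smooth real function on a Hermitian manifold is *$q$-positive* if the sum of any $q$ eigenvalues of its Levi form is positive. A *$q$-positive domain* is a relatively compact open set with smooth boundary which has a defining function that is $q$-positive along the boundary.

**Remark 3.2.** A $q$-positive function is $j$-positive for all $j\ge q$. Every 2-convex function is 2-positive for a suitable Hermitian metric [Dem, Chapter IX, Lemma 3.1]. Every pseudoconvex open subset of $\mathbb C^n$ is exhausted by 1-positive domains.

For an open set $\Omega$, let $\Omega_\varepsilon$ denote the set of its points at distance greater than $\varepsilon$ from the boundary.

**Proposition 3.3.** *Fix a compact subset $L$ of a Hermitian manifold, a $q$-positive function $\varphi$ near $L$, a partial connection $\nabla$ near $L$, and a number $M$. There is a constant $C$ with the following property.*

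*Let $\Omega\subset L$ be a $q$-positive domain. Let $A$ be a partial connection near $\overline\Omega$ with $|A-\nabla|\le M$ and $|F_A|\le M$ on $\Omega$. Let $f$ be a smooth $\operatorname{ad}P$-valued $(0,j)$-form near $\overline\Omega$, where $j\ge q$. Then there is a smooth $(0,j-1)$-form $\alpha$ on $\Omega$ such that*
$$|\alpha|\le C\varepsilon^{-C}\big(\|f\|_\infty+\|\bar\partial_Af\|_\infty\big),$$
$$|\bar\partial_A\alpha-f|\le C\varepsilon^{-C}\big(\|\bar\partial_Af\|_\infty+\|F_A\|_\infty\|f\|_\infty\big)$$
*on $\Omega_\varepsilon$ for $0<\varepsilon\le1$. The suprema are taken over $\Omega$.*

In particular, $\bar\partial_A\alpha=f$ if $A$ is integrable and $f$ is closed.

*Proof.* We use $L^2$ norms on $\Omega$ with weight $e^{-K\varphi}$. Let $S$ be the maximal closed extension of $\bar\partial_A$, and put $D=S+S^*$ on $\operatorname{Dom}S\cap\operatorname{Dom}S^*$.

Realize $\operatorname{ad}P$ as an orthogonal summand of a trivial bundle, and fix a partial connection on the complement. On the direct sum, $D$ is a bounded symmetric perturbation of $\bar\partial+\bar\partial^*$, with a bound independent of $K$, $\Omega$ and $A$. In particular, $D$ is self-adjoint.

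The Morrey–Kohn–Hörmander inequality ([Hör, §3.1], [MM, §1.4]) bounds a fixed multiple of $\|\bar\partial u\|^2+\|\bar\partial^*u\|^2$ from below by the sum of three terms: the Levi form of $K\varphi$ acting on $u$, a boundary Levi term, and a metric error term $-C\|u\|^2$. In degrees $\ge q$, the first term is at least $K\|u\|^2/C$ and the second is non-negative. Thus we can fix $K$, independently of $\Omega$ and $A$, such that
$$\|u\|^2\le\|Su\|^2+\|S^*u\|^2\qquad\text{for }u\in\operatorname{Dom}D\text{ of degree}\ge q.\tag{3.1}$$

By the Riesz theorem, there is $u\in\operatorname{Dom}D$ of degree $j$ with
$$(Su,Sv)+(S^*u,S^*v)=(f,v)$$
for all $v\in\operatorname{Dom}D$ of degree $j$. It is smooth in $\Omega$ by ellipticity. Put $\alpha=S^*u$ and $\beta=Su$. By (3.1), both $\|u\|$ and $\|\alpha\|$ are at most $\|f\|$.

Write $F$ for the bounded operator $[F_A,\cdot\,]$. For homogeneous $v\in\operatorname{Dom}D$ of degree $j$, $j+2$ or $j-2$, the product $(Du,Dv)$ equals $(f,v)$, $(Fu,v)$ or $(u,Fv)$, respectively. It vanishes in all other degrees. Since $D$ is self-adjoint, it follows that $\alpha,\beta\in\operatorname{Dom}D$. With $e=S^*\beta=f-S\alpha$ we obtain
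$$\begin{aligned}Du&=\alpha+\beta,& D\alpha&=f-e+F^*u,\\ D\beta&=Fu+e,& De&=Sf-F\alpha+F^*\beta.\end{aligned}\tag{3.2}$$
Put $m=\|\bar\partial_Af\|_\infty+\|F_A\|_\infty\|f\|_\infty$. Then
$$\|e\|^2=(Sf-F\alpha,\beta)\le Cm\|\beta\|,\qquad \|\beta\|^2\le\|Fu\|^2+\|e\|^2,$$
the latter by (3.1). Hence $\|\beta\|+\|e\|\le Cm$.

Finally, $D$ differs from a fixed first-order elliptic operator by a uniformly bounded term of order zero. The interior $L^p$ estimates and the Sobolev embedding therefore give the following statement. If a smooth tuple $U$ satisfies $|DU|\le C|U|+h$ on an open set, with $h$ constant, then
$$|U|\le C\varepsilon^{-C}(\|U\|+h)$$
at distance $\varepsilon/2$ from the boundary of that set. By (3.2), this applies to $(u,\alpha,\beta,e)$ on $\Omega$ and gives the first estimate. It then applies to $(\beta,e)$ on $\Omega_{\varepsilon/2}$, with $h=C\varepsilon^{-C}m$, and gives the second. ∎

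## 4. Extension across a bump

We write local coordinates as $z=(z_1,z')\in\mathbb C\times\mathbb C^{n-1}$ and put
$$Q_r=\{|z_1|<r,\ |z'|<r\}.$$
The symbol $\bar\partial'$ denotes $\bar\partial$ in the variables $z'$. The normal form mentioned in the introduction rests on the identity
$$F_{a\,d\bar z_1}=\bar\partial'a\wedge d\bar z_1,\tag{4.1}$$
whose right-hand side is linear in $a$.

**Definition 4.1.** A *bump* is a pair $\rho\ge\rho^+$ of 2-convex exhaustion functions on $X$, together with a chart containing $\overline Q_4$, such that

(a) $\rho-\rho^+$ is supported in $Q_{1/2}$;

(b) $\rho$ and $\rho^+$ are strictly plurisubharmonic in $z'$ on $\overline Q_4$.

We put $X_\tau=\{\rho<\tau\}$ and $X_\tau^+=\{\rho^+<\tau\}$. Note that $X_\tau\subset X_\tau^+\subset X_\tau\cup Q_{1/2}$.

**Proposition 4.2.** *Given a bump, let $A$ be an integrable partial connection on $X_c$, and let $c'<c$. Then $A$ can be approximated uniformly on $X_{c'}$ by integrable partial connections on $X^+_{c'}$.*

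The proof occupies the rest of the section. Fix a Hermitian metric for which $\rho$ is 2-positive. Choose $\lambda>0$ such that
$$\psi=\rho-\lambda|z'|^2$$
is plurisubharmonic in $z'$ on $\overline Q_4$. By Sard's theorem and properness, there is an interval $[c_0,c_1]$ of regular values of $\rho$ with
$$\max(c',\,c-\lambda/2)<c_0<c_1<c.$$

### 4.1. An almost integrable extension

**Lemma 4.3.** *There is a smooth trivialization of $P$ over $Q_4$ with the following property. For each $\eta>0$ there is a partial connection $B$ on $X^+_{c_1}$ such that*

(a) *$B=b\,d\bar z_1$ with $\bar\partial'b=0$ on $X^+_{c_1}\cap Q_{5/2}$;*

(b) *$|B-A|\le\eta$ on $X_{c_1}$, and $|F_B|\le\eta$ on $X^+_{c_1}$.*

*Proof.* We use the standard device of turning $z_1$ into a totally real parameter. For large $N$, the function $\rho(z)+N|w-\bar z_1|^2$ is plurisubharmonic on $Q_4\times\mathbb C$. Hence
$$W=\{(z,w)\in Q_4\times\mathbb C:\ \rho(z)+N|w-\bar z_1|^2<c\}$$
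is Stein and is Runge in $Q_4\times\mathbb C$. It projects to $X_c\cap Q_4$, so $(P,A)$ pulls back to a holomorphic principal bundle on $W$.

Choose a smooth section $s_0$ of $P$ over $Q_4$. By Grauert's Oka principle ([Gra], [For]), every continuous section of a holomorphic principal bundle over a Stein manifold is homotopic to a holomorphic one. Thus the pull-back of $s_0$ is homotopic to a holomorphic section $s$ over $W$.

The section $z\mapsto s(z,\bar z_1)$ over $X_c\cap Q_4$ is homotopic to $s_0$. Cutting off a smooth homotopy, we get a smooth section over $Q_4$ which agrees with it near the compact set $\{\rho\le c_1\}\cap\overline Q_3$. This is our trivialization. Near that compact set, $A=a\,d\bar z_1$, where $a$ is the restriction to $w=\bar z_1$ of the holomorphic function
$$s^{-1}\partial s/\partial w\colon W\to\mathfrak g.$$

By the Runge property, $a$ is approximated on the compact set by smooth functions $b$ on $Q_4$ with $\bar\partial'b=0$. Choose a cut-off function $\chi$ supported in $Q_3$ and equal to $1$ on $Q_{5/2}$. Put
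$$B=A+\chi(b-a)\,d\bar z_1\ \text{ on }X_{c_1},\qquad B=b\,d\bar z_1\ \text{ on }X^+_{c_1}\cap Q_{5/2}.$$
The two definitions agree on the overlap. By (4.1), the curvature is $(b-a)\,\bar\partial'\chi\wedge d\bar z_1$ on the first set and zero on the second. ∎

We fix this trivialization. There is no bound for $B$ on $X^+_{c_1}\setminus X_{c_1}$ as $\eta\to0$, and none will be used.

### 4.2. Improving the extension

**Lemma 4.4.** *There are positive constants $C$, $\varepsilon_0$ and $\kappa\le1/2$ with the following property. Let $0<\varepsilon\le\varepsilon_0$ and $0<\eta\le1$, and assume that*
$$c_0+6\varepsilon\le\tau\le c_1,\qquad 2+6\varepsilon\le r\le 5/2.$$
*Let $B$ be a partial connection on $X^+_\tau$ such that*

(a) *$B=b\,d\bar z_1$ with $\bar\partial'b=0$ on $X^+_\tau\cap Q_r$;*

(b) *$|B-A|\le1$ on $X_\tau$, and $|F_B|\le\eta$ on $X^+_\tau$.*

*Then there is a partial connection $\widetilde B$ on $X^+_{\tau-6\varepsilon}$ which satisfies* (a) *on $X^+_{\tau-6\varepsilon}\cap Q_{r-6\varepsilon}$, and for which*
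$$|\widetilde B-B|\le C\varepsilon^{-C}\eta^{1/2},\qquad |F_{\widetilde B}|\le C\varepsilon^{-C}\eta^{1+\kappa}.$$

*Proof.* Put $\tau_i=\tau-i\varepsilon$ and $r_i=r-i\varepsilon$. We write $x\lesssim y$ for $x\le C\varepsilon^{-C}y$, where $C$ is independent of $B,\tau,r,\varepsilon$ and $\eta$.

**Tubes.** We use the following covering twice. Let $\varrho$ be $\rho$ or $\rho^+$, and let $\ell\ge1$ be a Lipschitz constant for $\varrho$ on $Q_4$. Given $i$, choose discs $\Delta_\nu$ of radius $\varepsilon/8\ell$ with centres $\zeta_\nu$ in $\{|z_1|\le r_{i+1}\}$. Choose non-negative functions $\chi_\nu(z_1)$, supported in the concentric discs of half the radius, whose sum is $1$ near $\{|z_1|\le r_{i+1}\}$. We can arrange that both the number of discs and $|d\chi_\nu|$ are $\lesssim1$. Put
$$\omega_\nu=\{z':\ |z'|<r_i-\varepsilon/2,\ \ \varrho(\zeta_\nu,z')<\tau_i-\varepsilon/2\}.$$
The *tubes* $\Delta_\nu\times\omega_\nu$ are pseudoconvex and relatively compact in $\{\varrho<\tau_i\}\cap Q_{r_i}$. Each point of $\{\varrho<\tau_{i+1}\}\cap Q_{r_{i+1}}$ with $z_1\in\operatorname{supp}\chi_\nu$ lies in the corresponding tube, at distance at least $\varepsilon/16\ell$ from its boundary.

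**Step 1: Correction on the smaller domain.** Apply Proposition 3.3 with $q=2$, $\varphi=\rho$, $\Omega=X_{\tau_1}$ and $f=-F_B$. Since $\bar\partial_BF_B=0$, we get a $(0,1)$-form $\alpha$ with
$$|\alpha|\lesssim\eta,\qquad|\bar\partial_B\alpha+F_B|\lesssim\eta^2\qquad\text{on }X_{\tau_2}.\tag{4.2}$$

**Step 2: Restoring the normal form.** Take the tubes for $\varrho=\rho$ and $i=2$. On them, $B$ is uniformly bounded and integrable, and $|\bar\partial_B\alpha|\lesssim\eta^2$.

Apply Proposition 3.3 twice, on slightly smaller 1-positive domains, with the Euclidean metric, $q=1$ and $\varphi=|z|^2$. At all points of the $\nu$-th tube at distance more than $\varepsilon/32\ell$ from its boundary, we obtain a $(0,1)$-form $e_\nu$ and a function $\gamma_\nu$ with
$$\bar\partial_Be_\nu=\bar\partial_B\alpha,\qquad \bar\partial_B\gamma_\nu=\alpha-e_\nu,\qquad|e_\nu|\lesssim\eta^2,\qquad|\gamma_\nu|\lesssim\eta.$$
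On $X_{\tau_3}\cap Q_{r_3}$ put
$$\gamma=\sum\chi_\nu\gamma_\nu,\qquad e=\sum\chi_\nu e_\nu,\qquad v=-\sum\frac{\partial\chi_\nu}{\partial\bar z_1}\gamma_\nu.$$
Then
$$\alpha=\bar\partial_B\gamma+e+v\,d\bar z_1,\qquad |\gamma|+|v|\lesssim\eta,\qquad |e|+|\bar\partial_Be|\lesssim\eta^2.$$
The form $B$ has no $d\bar z'$-components, and $\sum\partial\chi_\nu/\partial\bar z_1=0$. Hence $\bar\partial'v$ is the $d\bar z'$-part of $\sum(\partial\chi_\nu/\partial\bar z_1)e_\nu$. In particular,
$$|\bar\partial'v|\lesssim\eta^2.\tag{4.3}$$

Let $\xi$ be a cut-off function supported in $Q_{r_3}$, equal to $1$ on $Q_{r_4}$, with $|d\xi|\lesssim1$. On $X_{\tau_3}$ define
$$\alpha_1=\alpha-\bar\partial_B(\xi\gamma)-\xi e.$$
We have $\bar\partial_B^2(\xi\gamma)=0$, because $B$ is integrable on the support of $\xi$. So (2.1) and (4.2) give
$$|\alpha_1|\lesssim\eta,\qquad|F_{B+\alpha_1}|\lesssim\eta^2,\qquad\alpha_1=v\,d\bar z_1\ \text{ on }X_{\tau_3}\cap Q_{r_4}.\tag{4.4}$$

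**Step 3: Extending the correction.** Fix a cut-off function $\theta_1$ supported in $Q_1$ and equal to $1$ near $\overline Q_{1/2}$. Fix a smooth function $\theta_2$ on $\mathbb R$ which is $0$ on $(-\infty,c-\lambda]$ and $1$ on $[c-\lambda/2,\infty)$. Put
$$\theta=1-\theta_1\cdot\theta_2(\rho).$$
This function vanishes near $X^+_{\tau_3}\setminus X_{\tau_3}$. Thus $\theta\alpha_1$ and $\theta v$ extend smoothly by zero over this set. By (4.3), we have $|\bar\partial'(\theta v)|\lesssim\eta^2$ off the support of $d\theta$. On that support we have $|\bar\partial'(\theta v)|\lesssim\eta$. Moreover,
$$\psi\ge c-2\lambda\ \text{ on }\operatorname{supp}d\theta,\qquad\psi\le c-4\lambda\ \text{ on }X^+_\tau\cap Q_4\cap\{|z'|\ge2\}.\tag{4.5}$$

Let $\Lambda\ge\lambda$ bound the oscillation of $\psi$ on $Q_4$. Define $K\ge0$ and $\kappa$ by
$$e^{K\Lambda}=\eta^{-1/2},\qquad\kappa=\lambda/2\Lambda,$$
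so that $e^{-K\lambda}=\eta^\kappa$. Choose $\varepsilon_0<1$ so small that $\psi$ varies by at most $\lambda/4$ between points at distance at most $\varepsilon_0$.

Take the tubes for $\varrho=\rho^+$ and $i=4$, and put $\psi_\nu=\psi(\zeta_\nu,\cdot)$. For $z_1\in\Delta_\nu$, let $h_\nu(z_1,\cdot)$ be the orthogonal projection of $(\theta v)(z_1,\cdot)$ onto the holomorphic functions in $L^2(\omega_\nu,e^{-2K\psi_\nu})$. The projection operator does not depend on $z_1$, so $h_\nu$ is smooth. By Hörmander's theorem [Hör, §2.2], the difference $w_\nu=\theta v-h_\nu$ satisfies
$$\int_{\omega_\nu}|w_\nu|^2e^{-2K\psi_\nu}\le C\int_{\omega_\nu}|\bar\partial'(\theta v)|^2e^{-2K\psi_\nu}\tag{4.6}$$
for each $z_1$, with $C$ depending only on the diameter of $Q_4$.

On $X^+_{\tau_5}\cap Q_{r_5}$ put $h=\sum\chi_\nu h_\nu$ and $w=\theta v-h=\sum\chi_\nu w_\nu$. Then $\bar\partial'h=0$. We convert (4.6) into pointwise bounds by means of the interior estimate
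$$|w_\nu(z)|\lesssim\|w_\nu(z_1,\cdot)\|_{L^2(V)}+\sup_V|\bar\partial'(\theta v)(z_1,\cdot)|,$$
where $V$ is the ball of radius $\varepsilon/16\ell$ about $z'$. This gives three bounds.

- Everywhere, $|w|\lesssim\eta e^{K\Lambda}=\eta^{1/2}$.
- If $|z_1|\ge2$, the slice misses $\operatorname{supp}d\theta$, so $|w|\lesssim\eta^2e^{K\Lambda}=\eta^{3/2}$.
- If $|z'|\ge2$, then $V$ misses $\operatorname{supp}d\theta$. By (4.5), the values of $\psi_\nu$ on the part of the slice in $\operatorname{supp}d\theta$ exceed its values on $V$ by at least $\lambda$. So $|w|\lesssim\eta e^{-K\lambda}+\eta^2e^{K\Lambda}$.

In particular,
$$|w|\lesssim\eta^{1+\kappa}\qquad\text{outside }Q_2.\tag{4.7}$$

Let $\xi_1$ be a cut-off function supported in $Q_{r_5}$, equal to $1$ on $Q_{r_6}$, with $|d\xi_1|\lesssim1$. On $X^+_{\tau_6}$ define
$$\widetilde B=B+\theta\alpha_1-\xi_1w\,d\bar z_1.$$
Then $|\widetilde B-B|\lesssim\eta^{1/2}$. On $Q_{r_6}$ we have $\widetilde B=(b+h)\,d\bar z_1$, which satisfies (a) and is integrable. On $Q_{r_5}\setminus Q_{r_6}$ we have $\theta=1$, and (4.1) gives
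$$F_{\widetilde B}=\big((1-\xi_1)\,\bar\partial'v-w\,\bar\partial'\xi_1\big)\wedge d\bar z_1.$$
This is $\lesssim\eta^{1+\kappa}$ by (4.3) and (4.7). Outside $Q_{r_5}$ we have $\widetilde B=B+\alpha_1$, and (4.4) applies. ∎

### 4.3. The iteration

*Proof of Proposition 4.2.* Decrease $\varepsilon_0$ so that $12\varepsilon_0\le\min(c_1-c_0,\,1/2)$. Put
$$\varepsilon_k=2^{-k}\varepsilon_0,\qquad\eta_{k+1}=\eta_k^{1+\kappa/2}.$$
If $\eta_0$ is sufficiently small, then $C\varepsilon_k^{-C}\eta_k^{\kappa/2}\le1$ for all $k$. Furthermore,
$$\delta=\eta_0+\sum_kC\varepsilon_k^{-C}\eta_k^{1/2}$$
tends to zero with $\eta_0$. We may assume $\delta\le1$.

Take $B_0$ from Lemma 4.3, with $\eta=\eta_0$. Starting from $\tau=c_1$ and $r=5/2$, apply Lemma 4.4 repeatedly with the parameters $\varepsilon_k$ and $\eta_k$. Its hypotheses persist, since $|B_k-A|\le\delta$ on the current sublevel set of $\rho$, and $|F_{B_k}|\le\eta_k$.

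All $B_k$ are defined on $X^+_{c_0}$, and they converge uniformly there. The limit is continuous and integrable, and it is within $\delta$ of $A$ on $X_{c_0}$. Lemma 2.2 finishes the proof. ∎

## 5. Holomorphic structures and Brauer groups

We now exhaust $X$ by bumps and derive the results stated in the introduction.

**Theorem 5.1.** *Let $\rho$ be a 2-convex exhaustion function on $X$, and let $A$ be an integrable partial connection on $P$ over $\{\rho<c\}$. Then $A$ can be approximated, uniformly on compact sets, by integrable partial connections on $P$ over $X$.*

*Proof.* Fix $R>c$. Each point of $X$ is the centre of a chart in which $\rho$ is strictly plurisubharmonic in $z'$ on $\overline Q_4$. Cover the compact set $\{\rho\le R+1\}$ by the boxes $Q_{1/2}$ of $m$ such charts. Choose smooth functions $\sigma_1,\dots,\sigma_m\ge0$, supported in the respective boxes, whose sum is $1$ on this compact set.

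For sufficiently small $\delta\in(0,1)$, all the functions
$$\rho_i=\rho-\delta(\sigma_1+\dots+\sigma_i),\qquad 0\le i\le m,$$
are strictly plurisubharmonic in $z'$ on the box $\overline Q_4$ of each chart. They are therefore 2-convex, and each pair $(\rho_{i-1},\rho_i)$ is a bump. For every $t\le R$ we have
$$\{\rho<t+\delta\}\subset\{\rho_m<t\}.$$

Apply Proposition 4.2 successively to these $m$ bumps, lowering the level by a sufficiently small amount each time. We see that an integrable partial connection on $\{\rho<t\}$ can be approximated, on any given compact subset, by integrable partial connections on $\{\rho<t+\delta/2\}$. Since $\delta$ does not depend on $t\le R$, finitely many repetitions reach $\{\rho<R\}$.

Now let $R$ run through a sequence tending to infinity, and choose summable errors on an exhaustion by compact sets. The resulting partial connections converge locally uniformly to a continuous integrable partial connection on $X$. It is as close to $A$ as we wish on a given compact subset of $\{\rho<c\}$. We conclude by Lemma 2.2. ∎

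**Corollary 5.2.** *Every topological principal $G$-bundle on a 2-complete manifold admits a holomorphic structure.*

*Proof.* Choose a smooth structure on the bundle and apply Theorem 5.1 with $c<\min\rho$. ∎

**Remark 5.3.** The manifold $\mathbb C^2\setminus\{0\}$ is 2-complete, and its Picard group is the infinite-dimensional space $H^1(\mathbb C^2\setminus\{0\},\mathcal O)$. So the uniqueness part of Grauert's theorem does not extend. A two-dimensional complex torus is 3-complete, as is its product with any Stein manifold. These manifolds carry topological line bundles whose first Chern class on the torus is not of type $(1,1)$. So the existence part fails for 3-complete manifolds in every dimension $\ge2$.

**Theorem 5.4.** *Let $X$ be a connected 2-complete manifold of dimension $n$.*

(a) *We have $\operatorname{Br}(X)=\operatorname{Br}'(X)\cong H^3(X,\mathbb Z)_{\mathrm{tors}}$.*

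(b) *A class is represented by a holomorphic Azumaya algebra of degree $m$ if and only if its image in $H^3(X,\mathbb Z)$ is represented by a topological one of degree $m$.*

(c) *If $n\le3$, every class of order $m$ is represented by a holomorphic Azumaya algebra of degree $m$.*

*Proof.* By Andreotti–Grauert [AG], the groups $H^2(X,\mathcal O_X)$ and $H^3(X,\mathcal O_X)$ vanish. The exponential sequence therefore gives an isomorphism
$$H^2(X,\mathcal O_X^\times)\cong H^3(X,\mathbb Z).$$
It takes the class of a holomorphic $\operatorname{PGL}_m$-bundle to the class of the underlying topological bundle. Hence (b) follows from Corollary 5.2 for $G=\operatorname{PGL}_m(\mathbb C)$.

On a finite-dimensional CW complex, every torsion class in $H^3(-,\mathbb Z)$ comes from a topological Azumaya algebra. This is due to Serre for finite complexes [Gro], and is [BH, Theorem 1.2] in general. Together with (b), it proves (a).

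For (c), perturb a 2-convex exhaustion function to a 2-convex Morse exhaustion function. Suppose its real Hessian at a critical point is negative definite on a real subspace $N$. Then its Levi form is negative definite on the complex subspace $N\cap iN$. This subspace has complex dimension at most one, so $\dim_{\mathbb R}N\le n+1$. Thus $X$ has the homotopy type of a CW complex of dimension at most $4$.

A class of order $m$ in $H^3(X,\mathbb Z)$ is the Bockstein of a class in $H^2(X,\mathbb Z/m)$. The map
$$B\operatorname{PGL}_m(\mathbb C)\to K(\mathbb Z/m,2)$$
has the 3-connected fibre $B\operatorname{SL}_m(\mathbb C)$. The obstructions to lifting this class to a topological $\operatorname{PGL}_m$-bundle therefore lie in degrees $\ge5$, and they vanish. Now (b) applies. ∎
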